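\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Disjoint Occurrence of Noncommuting Events]
{Disjoint-Occurrence Inequalities\\ for Noncommuting Events}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The van den Berg--Kesten--Reimer inequality, $P(A\circ B)\le P(A)P(B)$, bounds the probability that two events in a product space occur for disjoint reasons. In a quantum system the events are subspaces of a tensor product, and their projections need not commute. We prove the inequality for arbitrary subspaces when $P$ is relative dimension. More generally it holds in every faithful product state which leaves the events invariant, and without invariance it is false. We also prove noncommutative versions of the dual inequality of Kahn, Saks and Smyth and of Rudich's conjecture, and a dimension-free lower bound on the largest influence of an observable with local certificates.
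\end{abstract}
\maketitle

\section{Introduction and Preliminaries}\label{S:intro}

Let us first describe the problem without formalities. Two events $A,B$ in a product space occur disjointly if one set of coordinates forces $A$, whatever the other coordinates do, and a second set, disjoint from the first, forces $B$. The standard example is a pair of open paths in percolation having no bond in common. Writing $A\circ B$ for disjoint occurrence, van den Berg and Kesten \cite{vdBK} proved
\begin{equation}\label{E:BKR}
  P(A\circ B)\le P(A)P(B)
\end{equation}
for increasing events under a product measure, and conjectured it for all events. Reimer \cite{Re} proved the conjecture. Kahn, Saks and Smyth \cite{KSS} then found a dual inequality, which settled a conjecture of Rudich \cite{Ru} and, in the work of Smyth \cite{Sm}, one of Tardos. Versions of (\ref{E:BKR}) for certain dependent measures appear in \cite{vdBG}, \cite{vdBJ}.

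In a quantum system the product space becomes a tensor product and an event becomes a subspace. Unions become linear spans, and the simplest notion of probability is relative dimension. This is the setting of the quantum Lov\'asz local lemma of Ambainis, Kempe and Sattath \cite{AKS}. Disjoint occurrence keeps its meaning: a set of sites forces $A$ in a vector $\psi$ if no operation on the other sites can take $\psi$ out of $A$. The problem we address is whether (\ref{E:BKR}) survives.

There is reason for doubt. A span is in general much larger than a union, and the pieces which make up $A\circ B$ factor across different cuts of the system while being entangled across others. They need not have a common basis. Reimer's proof begins by conditioning on the set of coordinates where two configurations agree \cite{vdBF}, and ends with a lemma on families of subcubes. A second proof of that lemma comes out of Turturean's solution of the Aaronson--Ambainis conjecture (\cite{Tu}; see \cite{BDST}). Both are formulated for sets of points of a discrete cube. We have not found the noncommutative question posed or answered in print.

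We show that (\ref{E:BKR}) and its dual both hold, with no loss in the constant and no assumption on the subspaces. The proof does not use Reimer's theorem, which it contains as the diagonal case. Our applications carry the same consequences to quantum systems that the dual inequality has for Boolean functions. One of them, Theorem \ref{T:influence}, is a certificate version of the quantum Aaronson--Ambainis conjecture. We do not prove that conjecture itself.

We now give the definitions. Let $\Lambda$ be a finite set of \emph{sites}, and for $x\in\Lambda$ let $\mH_x$ be a finite-dimensional complex Hilbert space. For $\Theta\subset\Lambda$ put $\mH_\Theta=\bigotimes_{x\in\Theta}\mH_x$, and let $\mH=\mH_\Lambda$. An operator \emph{acts on} $\Theta$ if it has the form $X\otimes 1$ with $X$ an operator on $\mH_\Theta$; we do not distinguish $X$ from $X\otimes1$. A \emph{product operator} is one of the form $\bigotimes_{x\in\Lambda}g_x$.

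An \emph{event} is a linear subspace $A\subset\mH$, and $\Pi_A$ is the orthogonal projection onto it. A $\Theta$-\emph{cylinder} is an event of the form $V\otimes\mH_{\Theta^c}$, with $V$ a subspace of $\mH_\Theta$. A $\Theta$-cylinder is mapped into itself by every operator acting on $\Theta^c$. A sum of $\Theta$-cylinders is a $\Theta$-cylinder, so every event $A$ contains a largest one. We denote it $A_\Theta$, and we say that $A$ \emph{occurs on} $\Theta$ in the vector $\psi$ if $\psi\in A_\Theta$.

\begin{definition}\label{D:disjoint}
For events $A_1,\dots,A_m$ let
\begin{align*}
  A_1\circ\cdots\circ A_m
    &=\sum (A_1)_{\Theta_1}\cap\cdots\cap(A_m)_{\Theta_m}\ \subset\ \mH,\\
  A_1\diamond\cdots\diamond A_m
    &=\sum (A_1)_{\Theta_1}\otimes\cdots\otimes(A_m)_{\Theta_m}\ \subset\ \mH^{\otimes m},
\end{align*}
where both sums of subspaces run over all pairwise disjoint $\Theta_1,\dots,\Theta_m\subset\Lambda$.
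\end{definition}

The first of these is the event of \emph{disjoint occurrence}. In the second, each event is examined in its own copy of the system, but the responsible sets of sites must still be disjoint.

On any finite-dimensional Hilbert space we write $\tau$ for the normalized trace, and $\tau(A)=\tau(\Pi_A)$ for the \emph{relative dimension} of a subspace. A \emph{product state} is an operator $\rho=\bigotimes_x\rho_x$ with each $\rho_x$ positive definite of trace one. It assigns the probabilities
\[
  P(A)=\Tr(\rho\,\Pi_A),
\]
and $P^{\otimes m}$ denotes the probabilities assigned by $\rho^{\otimes m}$. We call $A$ \emph{invariant} if $\rho A=A$. If $E_r$ denotes the eigenspace of $\rho$ for the eigenvalue $r$, an invariant event satisfies
\begin{equation}\label{E:eigen}
  A=\bigoplus_r\,(A\cap E_r),\qquad P(A)=\sum_r r\dim(A\cap E_r).
\end{equation}
Sums and intersections of invariant events are invariant. If $A$ is invariant then so is $A_\Theta$, because $\rho A_\Theta$ is a $\Theta$-cylinder inside $A$. When every $\rho_x$ is scalar we have $P=\tau$, and every event is invariant.

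The next example shows that invariance cannot be dropped.

\begin{example}\label{Ex:two}
Take two sites, each carrying $\CC^2$, and let $a=(1,1)$, $b=(1,2)$. Let
\[
  A=(a\otimes b)^\perp=a^\perp\otimes\CC^2+\CC^2\otimes b^\perp,\qquad
  B=(b\otimes a)^\perp=b^\perp\otimes\CC^2+\CC^2\otimes a^\perp.
\]
Then $A\circ B$ contains the two lines $a^\perp\otimes a^\perp$ and $b^\perp\otimes b^\perp$, so it equals the plane $A\cap B$. For relative dimension, (\ref{E:BKR}) reads $1/2\le 9/16$.

Now let $\rho$ be the projection onto $e=(1,0)\otimes(1,0)$. The unit vectors $\alpha=a\otimes b/\sqrt{10}$ and $\beta=b\otimes a/\sqrt{10}$ satisfy $\langle\alpha,e\rangle=\langle\beta,e\rangle=1/\sqrt{10}$ and $\langle\alpha,\beta\rangle=9/10$. The projection of $e$ onto their span is parallel to $\alpha+\beta$ and has squared length $2/19$. Hence
\[
  P(A\circ B)=\frac{17}{19}>\frac{81}{100}=P(A)P(B).
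\]
By continuity the strict inequality persists for positive definite product states near $\rho$.
\end{example}

\section{Specific Models}\label{S:models}

Classical product spaces are the diagonal case. Let $\Omega=\prod_x J_x$ with each $J_x$ finite, and let $\mH_x=\CC^{J_x}$, so that $\mH$ has an orthonormal basis $\{e_\omega:\omega\in\Omega\}$. Identify $F\subset\Omega$ with $A=\operatorname{span}\{e_\omega:\omega\in F\}$. If $v\otimes\mH_{\Theta^c}\subset A$, then every configuration on $\Theta$ in the support of $v$ has all its extensions in $F$. Thus $A_\Theta$ is spanned by those $e_\omega$ for which $\omega_\Theta$ forces $F$, and Definition \ref{D:disjoint} gives the usual operations. A product measure with positive weights is a diagonal product state, and it leaves all such events invariant.

Local Hamiltonians supply noncommuting examples. For $k\ge1$, we say that an event is $k$-\emph{generated} if it is a sum of cylinders, each a $\Theta$-cylinder for some $\Theta$ with $|\Theta|\le k$. It is $k$-\emph{constrained} if its orthogonal complement is $k$-generated. In the diagonal case these include the events described by disjunctive and conjunctive normal forms of width $k$, respectively. Suppose $h=\sum_\alpha h_\alpha$, where each $h_\alpha$ is positive semidefinite and acts on at most $k$ sites. The range of $h$ is the sum of the ranges of the $h_\alpha$, so $\ker h$ is $k$-constrained, and every $k$-constrained event arises in this way. The Hamiltonian is \emph{frustration-free} if $\ker h\ne0$. The local lemma of \cite{AKS} guarantees this when the terms have small relative rank and each overlaps few others. We will place no restriction on the number of terms or on their overlaps.

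An \emph{observable} is a Hermitian operator $M$ on $\mH$. Write $\|M\|_2^2=\tau(M^2)$. For $G\subset\Lambda$, let $\EE_GM$ be the normalized partial trace of $M$ over $G$, tensored with the identity on $\mH_G$. The \emph{influence} of a site $x$ is
\[
  \Inf_x(M)=\|M-\EE_{\{x\}}M\|_2^2;
\]
see \cite{MO}, \cite{RWZ}. The maps $\EE_{\{x\}}$ are commuting orthogonal projections for the trace inner product, and their product over $x\in G$ is $\EE_G$. Therefore
\begin{equation}\label{E:poincare}
  \|M-\EE_GM\|_2^2\le\sum_{x\in G}\Inf_x(M).
\end{equation}

A Boolean function has an influential variable if it has a shallow decision tree \cite{OSSS}, and hence if both of its values have short certificates. Turturean \cite{Tu} proved a stronger inequality of this kind, for fractional certificates. From it he deduced the conjecture of Aaronson and Ambainis \cite{AA} that a polynomial of degree $d$, bounded by $1$ on the cube, has a variable of influence at least $\operatorname{poly}(\Var/d)$. The same statement for observables on qubits is the quantum Aaronson--Ambainis conjecture; see \cite{SVZ}.

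\section{Statements of Main Theorems}\label{S:main}

The proofs are collected in Section \ref{S:proofs}. Our principal result is the noncommutative form of (\ref{E:BKR}).

\begin{theorem}\label{T:BKR}
Let $\rho$ be a product state and let $A_1,\dots,A_m$ be invariant events. Then
\[
  P(A_1\circ\cdots\circ A_m)\le P(A_1)\cdots P(A_m).
\]
In particular, for all subspaces $A,B\subset\mH$,
\[
  \dim(A\circ B)\,\dim\mH\le\dim A\,\dim B.
\]
\end{theorem}

Equality holds for cylinders over disjoint sets of sites. For the Hamiltonian $h$ of Section \ref{S:models}, we may take every $A_j$ to be the range of $h$. It follows that the vectors annihilated by all products of $m$ terms acting on disjoint sets form a space of relative dimension at least $1-(1-\tau(\ker h))^m$.

The dual inequality bounds an intersection from below. For two classical events it is the theorem of Kahn, Saks and Smyth \cite{KSS}.

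\begin{theorem}\label{T:dual}
Let $\rho$ be a product state and let $A_1,\dots,A_m$ be invariant events. Then
\[
  P^{\otimes m}(A_1\diamond\cdots\diamond A_m)\le P(A_1\cap\cdots\cap A_m).
\]
\end{theorem}

Both theorems come from a single statement: however the events are moved relative to one another, site by site, their intersection remains at least as probable as their original disjoint occurrence.

\begin{theorem}\label{T:moved}
Let $\rho$ be a product state and let $A_1,\dots,A_m$ be invariant events. For each $j$ let $g_j=\bigotimes_x g_{j,x}$ be an invertible product operator, with $g_{j,x}$ commuting with $\rho_x$ for all $x$. Then
\[
  P(A_1\circ\cdots\circ A_m)\le P(g_1A_1\cap\cdots\cap g_mA_m).
\]
\end{theorem}

The remaining results use relative dimension. The first produces an influential site from local certificates. Its bounds depend neither on the number of sites nor on the dimensions of the $\mH_x$.

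\begin{theorem}\label{T:influence}
Let $M$ be an observable, let $a>b$, and let $A,B$ be events such that
\[
  \langle\psi,M\psi\rangle\ge a|\psi|^2\ \text{ for }\psi\in A,\qquad
  \langle\psi,M\psi\rangle\le b|\psi|^2\ \text{ for }\psi\in B.
\]

(i) If $A$ is $k$-generated and $B$ is $\ell$-generated, then
\[
  \max_x\Inf_x(M)\ge\frac{(a-b)^2\,\tau(A)\tau(B)}{4k\ell}.
\]

(ii) If $A$ is $k$-constrained and $B$ is $\ell$-constrained, then
\[
  \max_x\Inf_x(M)\ge\frac{(a-b)^2\,\tau(A)^2\tau(B)^2}{4k\ell}.
\]
\end{theorem}

For a Boolean function and its two level sets, (i) is Turturean's inequality for ordinary certificates, up to the factor $4$. The tribes function on $n$ bits has $k\ell=n$ and influences of order $(\log n)/n$, so the power of $k\ell$ cannot be improved.

\begin{remark}\label{R:AA}
To pass from Theorem \ref{T:influence} to the quantum Aaronson--Ambainis conjecture, one would have to obtain certificates from a bound on the degree. We do not know how to do this for noncommuting observables.
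\end{remark}

Two subspaces of relative dimension $1/2$ typically meet only in $0$. For kernels of local Hamiltonians, symmetry of one of them is enough to force an intersection of nearly the size that independence would predict.

\begin{theorem}\label{T:ground}
Suppose all the $\mH_x$ are equal. Let $K$ be $k$-constrained and let $L$ be $\ell$-constrained. If $K$ is preserved by a transitive group of permutations of the sites, then
\[
  \tau(K\cap L)\ge\tau(K)\tau(L)-\frac{k\ell}{|\Lambda|}.
\]
\end{theorem}

Thus the sum of the two Hamiltonians is frustration-free as soon as $\tau(K)\tau(L)>k\ell/|\Lambda|$.

Finally, Rudich's conjecture says that if most configurations lie in exactly one of a given family of cylinders, then the cylinders sharing a variable with some fixed member cover a positive fraction of the space. In the diagonal case the quantity $u$ below is the probability of lying in exactly one cylinder. The constant we obtain is that of \cite{KSS}.

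\begin{theorem}\label{T:rudich}
For $\alpha$ in a finite set $I$, let $C_\alpha$ be a $\Theta_\alpha$-cylinder, with $\Theta_\alpha$ nonempty. For $J\subset I$ let $S_J=\sum_{\alpha\in J}C_\alpha$, and put
\[
  u=\sum_{\alpha\in I}\bigl(\tau(S_I)-\tau(S_{I\setminus\{\alpha\}})\bigr).
\]
If $u\ge1-\ep$ with $0\le\ep<1$, then for some $\alpha\in I$,
\[
  \tau\Bigl(\sum_{\beta:\,\Theta_\beta\cap\Theta_\alpha\ne\emptyset}C_\beta\Bigr)
  \ge1-\ep-\frac{4\ep}{1-\ep}.
\]
\end{theorem}

\section{Proofs}\label{S:proofs}

It helps to recall the splitting proof of (\ref{E:BKR}) for increasing events \cite{vdBF}, \cite{vdBK}. Each coordinate is given a second, independent copy. At first $A$ and $B$ both read the first copy. Then $B$ is switched to the second copy, one coordinate at a time, and one checks that no switch lowers the probability of disjoint occurrence. At the end the events are independent. The check uses monotonicity.

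We carry out the splitting continuously, replacing the exchange of two copies by a linear combination of the exchange and the identity. A vector in which $A$ and $B$ occur disjointly can follow this motion, if we move only the sites responsible for $B$. Linear independence of such vectors holds at the start, so it holds at all but finitely many times. At the final time the vectors may become dependent, but their span has a limit of undiminished dimension. Semicontinuity of dimension is a standard tool, used for quantum satisfiability in \cite{LMSS}. Here is the form we need.

\begin{proposition}\label{P:deform}
Let $A_1,\dots,A_m$ be events, let $g_j=\bigotimes_xg_{j,x}$ be invertible product operators, and let $E\subset\mH$ be a subspace mapped into itself by every $g_{j,x}$. Let $\psi_1,\dots,\psi_q\in E$ be linearly independent. Suppose that for each $i\le q$ there are pairwise disjoint sets $\Theta_{i,1},\dots,\Theta_{i,m}$ such that $A_j$ occurs on $\Theta_{i,j}$ in $\psi_i$, for all $j$. Then
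\[
  \dim\bigl(E\cap g_1A_1\cap\cdots\cap g_mA_m\bigr)\ge q.
\]
\end{proposition}

\begin{proof}
For $t\in[0,1]$ and $\Theta\subset\Lambda$ define
\[
  g_{j,x}(t)=(1-t)1+t\,g_{j,x},\qquad
  g_{j,\Theta}(t)=\prod_{x\in\Theta}g_{j,x}(t),
\]
and let
\begin{equation}\label{E:psit}
  \psi_i(t)=\prod_{j=1}^m g_{j,\Theta_{i,j}}(t)\,\psi_i.
\end{equation}
The factors in (\ref{E:psit}) act on disjoint sets, so they commute. Each $\psi_i(t)$ lies in $E$ and is a polynomial in $t$.

The determinant of $g_{j,x}(t)$ is a polynomial which is nonzero at $t=0$. The same is true of some $q\times q$ minor of the matrix with columns $\psi_1(t),\dots,\psi_q(t)$. Hence for all $t$ outside a finite set $Z$, every $g_{j,x}(t)$ is invertible and
\[
  W(t)=\operatorname{span}\{\psi_1(t),\dots,\psi_q(t)\}
\]
has dimension $q$. For $t\notin Z$ and every $i,j$,
\[
  g_{j,\Lambda}(t)^{-1}\psi_i(t)
  =g_{j,\Lambda\setminus\Theta_{i,j}}(t)^{-1}
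   \prod_{j'\ne j}g_{j',\Theta_{i,j'}}(t)\,\psi_i.
\]
By disjointness, the operator on the right acts on $\Lambda\setminus\Theta_{i,j}$. It therefore maps the cylinder $(A_j)_{\Theta_{i,j}}$ into itself. This cylinder contains $\psi_i$ and lies in $A_j$, so
\begin{equation}\label{E:inside}
  g_{j,\Lambda}(t)^{-1}W(t)\subset A_j\qquad\text{for all $j$ and all }t\notin Z.
\end{equation}

Choose $t_n\to1$ outside $Z$, and an orthonormal basis $\phi_1^n,\dots,\phi_q^n$ of $W(t_n)$. Along a subsequence these converge to orthonormal vectors $\phi_1,\dots,\phi_q\in E$. Since $g_{j,\Lambda}(1)=g_j$ is invertible, $g_{j,\Lambda}(t_n)^{-1}\to g_j^{-1}$. Passing to the limit in (\ref{E:inside}) gives $g_j^{-1}\phi_i\in A_j$ for all $i,j$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:moved}]
Let $D=A_1\circ\cdots\circ A_m$ and fix an eigenspace $E_r$ of $\rho$. Each summand $\bigcap_j(A_j)_{\Theta_j}$ of $D$ is invariant, so the orthogonal projection onto $E_r$ maps it into itself. Hence $D\cap E_r$ is the sum of the subspaces $E_r\cap\bigcap_j(A_j)_{\Theta_j}$, and it has a basis each member of which lies in one of them. Every $g_{j,x}$ commutes with $\rho$ and so preserves $E_r$. By Proposition \ref{P:deform},
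\[
  \dim(D\cap E_r)\le\dim\bigl(E_r\cap g_1A_1\cap\cdots\cap g_mA_m\bigr).
\]
Both $D$ and $\bigcap_jg_jA_j$ are invariant. Multiply by $r$, sum, and use (\ref{E:eigen}).
\end{proof}

From now on we regard $\mH^{\otimes m}=\bigotimes_x\mH_x^{\otimes m}$ as a system with the same sites as $\mH$, and with the product state $\rho^{\otimes m}$. For an event $A\subset\mH$ let
\[
  A^{(j)}=\mH^{\otimes(j-1)}\otimes A\otimes\mH^{\otimes(m-j)}
\]
be the event that $A$ holds in the $j$th copy. It is invariant if $A$ is. Since $(A_\Theta)^{(j)}$ is a $\Theta$-cylinder inside $A^{(j)}$,
\begin{equation}\label{E:copy}
  (A_\Theta)^{(j)}\subset(A^{(j)})_\Theta.
\end{equation}

\begin{proof}[Proof of Theorems \ref{T:BKR} and \ref{T:dual}]
Let $g_{j,x}$ exchange the first and $j$th factors of $\mH_x^{\otimes m}$, with $g_{1,x}=1$. It is invertible and commutes with $\rho_x^{\otimes m}$. The product operator $g_j$ exchanges $A_j^{(1)}$ and $A_j^{(j)}$.

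By (\ref{E:copy}), $(A_1\circ\cdots\circ A_m)^{(1)}\subset A_1^{(1)}\circ\cdots\circ A_m^{(1)}$. So Theorem \ref{T:moved} gives
\[
  P(A_1\circ\cdots\circ A_m)
  \le P^{\otimes m}\Bigl(\bigcap_jA_j^{(j)}\Bigr)
  =P^{\otimes m}(A_1\otimes\cdots\otimes A_m)=\prod_jP(A_j).
\]
Again by (\ref{E:copy}), $A_1\diamond\cdots\diamond A_m\subset A_1^{(1)}\circ\cdots\circ A_m^{(m)}$. So the same theorem gives
\[
  P^{\otimes m}(A_1\diamond\cdots\diamond A_m)
  \le P^{\otimes m}\Bigl(\bigcap_jA_j^{(1)}\Bigr)
  =P\Bigl(\bigcap_jA_j\Bigr).\qedhere
\]
\end{proof}

We turn to Theorem \ref{T:influence}, and take $m=2$. For $G\subset\Lambda$ let $s_G$ be the unitary on $\mH\otimes\mH$ which exchanges the two copies of $\mH_x$ for each $x\in G$. The events $A^{(1)}$ and $s_GB^{(1)}$ read different copies of the sites in $G$ and the same copy of all other sites; that is, only $G$ is split. The next proposition says that for locally generated events, splitting a bounded number of sites already yields nearly as large an intersection as splitting all of them.

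\begin{proposition}\label{P:few}
Let $A$ be $k$-generated, let $B$ be $\ell$-generated, and let $0<\eta<1$. There exists $G\subset\Lambda$ with $|G|\le k\ell/\eta$ such that
\[
  \tau\bigl(A^{(1)}\cap s_GB^{(1)}\bigr)\ge(1-\eta)\,\tau(A)\tau(B).
\]
\end{proposition}

\begin{proof}
We may assume $A,B\ne0$. Choose a basis $\{v_i\}$ of $A$ and sets $\Theta_i$ with $|\Theta_i|\le k$ and $v_i\in A_{\Theta_i}$. Likewise choose a basis $\{w_j\}$ of $B$ and sets $\Gamma_j$ with $|\Gamma_j|\le\ell$ and $w_j\in B_{\Gamma_j}$. Let $\lambda_x$ be the fraction of the indices $i$ with $x\in\Theta_i$, and $\mu_x$ the fraction of the indices $j$ with $x\in\Gamma_j$. Then $\sum_x\lambda_x\le k$ and $\sum_x\mu_x\le\ell$, so by the Cauchy--Schwarz inequality
\begin{equation}\label{E:CS}
  \sum_x\sqrt{\lambda_x\mu_x}\le\sqrt{k\ell}.
\end{equation}
Let $G=\{x:\sqrt{\lambda_x\mu_x}>\eta/\sqrt{k\ell}\}$. By (\ref{E:CS}) we have $|G|\le k\ell/\eta$ and $\sum_{x\notin G}\lambda_x\mu_x\le\eta$. Call a pair $(i,j)$ \emph{good} if $\Theta_i\cap\Gamma_j\subset G$. By a union bound, at least $(1-\eta)\dim A\dim B$ pairs are good.

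We now assign sites to $\mH\otimes\mH$ differently. Each $x\notin G$ remains one site, carrying $\mH_x\otimes\mH_x$. Each $x\in G$ becomes two sites $(x,1)$ and $(x,2)$, one for each copy. In the vector $v_i\otimes w_j$, the events $A^{(1)}$ and $B^{(2)}$ occur respectively on
\[
  (\Theta_i\setminus G)\cup(G\times\{1\})\quad\text{and}\quad
  (\Gamma_j\setminus G)\cup(G\times\{2\}),
\]
and these sets are disjoint when $(i,j)$ is good. The vectors $v_i\otimes w_j$ are linearly independent, and $s_{G^c}$ is a product operator for the new sites. Proposition \ref{P:deform}, with $g_1=1$, $g_2=s_{G^c}$ and $E=\mH\otimes\mH$, shows that the dimension of $A^{(1)}\cap s_{G^c}B^{(2)}$ is at least the number of good pairs. Since $s_{G^c}B^{(2)}=s_{G^c}s_\Lambda B^{(1)}=s_GB^{(1)}$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:influence}]
We may assume $A,B\ne0$. Fix any $G\subset\Lambda$, and let
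\[
  W=A^{(1)}\cap s_GB^{(1)},\qquad M_1=M\otimes1,\qquad D=M_1-s_GM_1s_G.
\]
The compression of $M_1$ to $A^{(1)}$ is at least $a$, and the compression of $s_GM_1s_G$ to $s_GB^{(1)}$ is at most $b$. So $\langle\psi,D\psi\rangle\ge(a-b)|\psi|^2$ on $W$. By the min-max principle, at least $\dim W$ eigenvalues of $D$ are $a-b$ or larger. Since $s_GDs_G=-D$, equally many are $b-a$ or smaller. Thus
\[
  \tau(D^2)\ge2(a-b)^2\tau(W).
\]

To compute the left side, write $M=\sum_iX_i\otimes Y_i$ with $X_i$ acting on $G^c$ and $Y_i$ on $G$. Then
\[
  \tau(M_1\,s_GM_1s_G)=\sum_{i,j}\tau(X_iX_j)\tau(Y_i)\tau(Y_j)=\|\EE_GM\|_2^2,
\]
so $\tau(D^2)=2\|M-\EE_GM\|_2^2$. With (\ref{E:poincare}) we obtain
\begin{equation}\label{E:infW}
  \sum_{x\in G}\Inf_x(M)\ge(a-b)^2\tau(W).
\end{equation}

For (i), take $G$ from Proposition \ref{P:few} with $\eta=1/2$. Then $|G|\le2k\ell$ and $\tau(W)\ge\tau(A)\tau(B)/2$, and (\ref{E:infW}) gives the result.

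For (ii) we use the identity
\begin{equation}\label{E:perp}
  \tau(U\cap V)-\tau(U)\tau(V)=\tau(U^\perp\cap V^\perp)-\tau(U^\perp)\tau(V^\perp).
\end{equation}
It holds for all subspaces, since $U^\perp\cap V^\perp=(U+V)^\perp$ and $\tau(U+V)=\tau(U)+\tau(V)-\tau(U\cap V)$. Apply Proposition \ref{P:few} to $A^\perp$ and $B^\perp$ with $\eta=\tau(A)\tau(B)/2$. For the resulting $G$, (\ref{E:perp}) with $U=A^{(1)}$ and $V=s_GB^{(1)}$ yields
\[
  \tau(W)\ge\tau(A)\tau(B)-\eta=\tfrac12\tau(A)\tau(B).
\]
As $|G|\le2k\ell/(\tau(A)\tau(B))$, the result again follows from (\ref{E:infW}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ground}]
Let $A=K^\perp$ and $B=L^\perp$; we may assume both are nonzero. Choose $v_i,\Theta_i,w_j,\Gamma_j$ as in the proof of Proposition \ref{P:few}. The group acts unitarily and so preserves $A$. Hence for each element $\gamma$, the vectors $\gamma v_i$ form a basis of $A$, with $\gamma v_i\in A_{\gamma\Theta_i}$.

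If $\gamma$ is chosen uniformly, then by transitivity $\gamma\Theta_i$ meets $\Gamma_j$ with probability at most $k\ell/|\Lambda|$. Fix a $\gamma$ for which this happens for at most that fraction of the pairs $(i,j)$. For the other pairs, the vectors $\gamma v_i\otimes w_j$ are linearly independent and lie in $A\diamond B$. By Theorem \ref{T:dual},
\[
  \tau(A\cap B)\ge\tau(A\diamond B)\ge\Bigl(1-\frac{k\ell}{|\Lambda|}\Bigr)\tau(A)\tau(B).
\]
Now apply (\ref{E:perp}).
\end{proof}

For the last theorem we follow \cite{KSS} in deducing Rudich's statement from the dual inequality. Counting of configurations is replaced by counting of basis vectors.

\begin{proof}[Proof of Theorem \ref{T:rudich}]
Let $\sigma=\tau(S_I)$ and $u_\alpha=\sigma-\tau(S_{I\setminus\{\alpha\}})$. Adding $C_\alpha$ to a subspace $U$ raises its relative dimension by $\tau(C_\alpha)-\tau(C_\alpha\cap U)$, which is at least $u_\alpha$ when $U\subset S_{I\setminus\{\alpha\}}$. Adding the cylinders with $\alpha\notin J$ to $S_J$ one at a time, we get
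\[
  \tau(S_J)\le\sigma-\sum_{\alpha\notin J}u_\alpha\qquad\text{for every }J\subset I.
\]
Taking $J$ empty shows that $\sigma\ge u\ge1-\ep$. Applying the bound to both $J$ and $I\setminus J$ shows that
\begin{equation}\label{E:small}
  \tau(S_J\cap S_{I\setminus J})=\tau(S_J)+\tau(S_{I\setminus J})-\sigma\le\sigma-u\le\ep.
\end{equation}

Choose a basis of $S_I$ from $\bigcup_\alpha C_\alpha$, and assign each basis vector to one cylinder containing it. Let $p_\alpha\dim\mH$ be the number assigned to $C_\alpha$, so that $\sum_\alpha p_\alpha=\sigma$. Write $\alpha\perp\beta$ when $\Theta_\alpha\cap\Theta_\beta=\emptyset$; this forces $\alpha\ne\beta$. If $\alpha\in J$, $\beta\notin J$ and $\alpha\perp\beta$, then the tensor product of a vector assigned to $C_\alpha$ with one assigned to $C_\beta$ lies in $S_J\diamond S_{I\setminus J}$. These products are linearly independent, so Theorem \ref{T:dual} and (\ref{E:small}) give
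\[
  \sum_{\alpha\in J,\ \beta\notin J,\ \alpha\perp\beta}p_\alpha p_\beta\le\ep.
\]
Averaging over all $J\subset I$, we find that the sum of $p_\alpha p_\beta$ over all ordered pairs with $\alpha\perp\beta$ is at most $4\ep$. Hence some $\alpha$ satisfies $\sum_{\beta\perp\alpha}p_\beta\le4\ep/\sigma$. The basis vectors assigned to the remaining cylinders span a space of relative dimension at least
\[
  \sigma-\frac{4\ep}{\sigma}\ge1-\ep-\frac{4\ep}{1-\ep}.\qedhere
\]
\end{proof}

\end{document}
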